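\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{On the rank stability of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the fundamental group of a closed
orientable surface of genus at least $2$ is stable in the normalized
rank metric over every field, with no change in the size of the
matrices. We deduce this from the uniform openness of the product of
two commutators, for which we obtain a polynomial modulus whose main
term is optimal.
\end{abstract}

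\maketitle

\section{Introduction}

\subsection{Motivation}

Let $k$ be a field. The group $GL_n(k)$ carries the bi-invariant metric
$\frac1n\rk(g-h)$, a linear analogue of the Hamming metric on
permutations. A finitely presented group
$\Gamma=\langle S\mid\mathcal R\rangle$ is called \textbf{rank stable}
over $k$ if for every $\varepsilon>0$ there is $\delta>0$ with the
following property. For every $n$ and every map $f:S\to GL_n(k)$ with
$$\rk(f(v)-1)\le\delta n\quad\text{for all }v\in\mathcal R,$$
there is a homomorphism $f':\Gamma\to GL_n(k)$ with
$\rk(f(s)-f'(s))\le\varepsilon n$ for all $s\in S$. This does not
depend on the presentation.

Arzhantseva and P\u aunescu \cite{AP17} used the rank metric to define
linear sofic groups, and they raised the stability problem for the
commutator in \cite{AP15}. Here we study the same problem in higher
genus, that is, for the groups
$$\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle,
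\qquad g\ge2,$$
where $[a,b]=aba^{-1}b^{-1}$.

The main difficulty is that $f'$ must have the same dimension as $f$.
Deleting a few rows and columns from a representation gives, after a
small perturbation, an approximate representation. Stability therefore
says in particular that every representation of dimension $n$ is close
to one of dimension $n-1$, even if it has no nearly invariant subspace.

\subsection{Description of Our Results}

Put $\theta=1/5$ if $k$ is infinite and $\theta=1/9$ if $k$ is finite,
and let
$$\beta(r,n)=\sqrt{rn}+n^{1-\theta}.$$
For $1\le r\le n$ we have $\beta(r,n)/n\le2(r/n)^\theta$. All constants
implied by $O(\cdot)$ in this paper are absolute.

\begin{theorem}[Theorem \ref{thm:groups}]\label{thm:A}
For every $g\ge2$, the group $\Gamma_g$ is rank stable over every field.
More precisely, if $A_i,B_i\in GL_n(k)$ and
$$\rk\big([A_1,B_1]\cdots[A_g,B_g]-1\big)=r,$$
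then one obtains a homomorphism $\Gamma_g\to GL_n(k)$ by changing each
matrix in rank $O(\beta(r,n))$.
\end{theorem}

We also prove rank stability for cocompact Fuchsian groups of genus at
least $2$ over every field, and for all closed hyperbolic surfaces,
orientable or not, over infinite fields. These results come from a
relative statement, in which the boundary monodromy is prescribed.

\begin{theorem}[Theorem \ref{thm:open}]\label{thm:B}
Let $n\ge3$, $Y,X,A,B\in GL_n(k)$ and $D\in SL_n(k)$. If
$\rk([Y,X][A,B]-D)=r$, then one obtains a solution of $[Y,X][A,B]=D$ in
$GL_n(k)$ by changing $Y,X,A,B$ in rank $O(\beta(r,n))$.
\end{theorem}

The term $\sqrt{rn}$ here cannot be improved.

\begin{theorem}[Theorem \ref{thm:lower}]\label{thm:C}
Let $k$ be algebraically closed and $2\le r\le n$. There are
$Y,X,A,B,D$ as above for which every solution differs from one of
$Y,X,A,B$ in rank at least $\sqrt{rn}/16$.
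\end{theorem}

Thus Theorem \ref{thm:B} is optimal up to a constant when $k$ is
algebraically closed and $r\ge n^{3/5}$. We do not claim optimality for
Theorem \ref{thm:A}, and we do not treat the torus or Fuchsian groups of
genus $0$ or $1$.

The idea is to compare two operations. Call the rank of the error in the
relation its defect. \emph{Extension} adds $u$ dimensions and removes any
defect of size at most $2u$. \emph{Compression} removes
$u\approx\varepsilon n$ dimensions and replaces a defect $\rho$ by
roughly
$$(1-\varepsilon)\rho+2u.$$
The two terms $2u$ agree exactly. If we compress twice, the second
compression removes a fraction $\varepsilon$ of the defect created by the
first. This saving has order $\varepsilon^2n$. Once it exceeds the
original defect, a single extension gives an exact solution of the
original size.

\subsection{Structure of the Paper}

In Section \ref{sec:linear}, we construct the subspaces along which we
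compress.

In Section \ref{sec:operations}, we define compression and extension and
estimate their effect on the defect.

In Section \ref{sec:stability}, we prove Theorems \ref{thm:A} and
\ref{thm:B}.

In Section \ref{sec:lower}, we prove Theorem \ref{thm:C}.

\subsection{Relations to Other Work}

Elek and Grabowski \cite{EG} proved that unitary or self-adjoint matrices
which almost commute in the rank metric are close to commuting matrices.
Bauer, Blachar and Greenfeld \cite{BBG} developed rank stability for
associative and Lie algebras. We know of no published proof of rank
stability for a closed hyperbolic surface group.

For permutations, Lazarovich, Levit and Minsky \cite{LLM} proved that
$\Gamma_g$ is flexibly stable, which means that one may enlarge the
underlying set. The obstruction to stability that comes from deleting a
point was used by Becker and Lubotzky \cite{BL} for groups with property
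(T).

Several of our tools are classical. The normal form in Lemma
\ref{lem:pencil} is due to Kronecker, and in the language of feedback to
Brunovsk\'y \cite{Bru}. Cutting it into equal pieces is an instance of
the linear F\o lner tilings used in \cite{EG}. Producing commutators from
triangular factorizations goes back at least to Sourour \cite{Sou}, and
alternating products of unipotent matrices are familiar from Stokes data
\cite{Boa}. The dimension count in Section \ref{sec:lower} is the usual
one for general representations of quivers \cite{Sch}.

\section{Linear Algebra in the Rank Metric}\label{sec:linear}

Throughout, $V$ is a vector space of dimension $n$ over $k$. If $k$ is
finite, $q$ denotes its cardinality.

\subsection{Basic Facts}

On $GL(V)$, the number $\rk(g-h)$ is invariant under inversion and under
multiplication on either side. Hence changing the letters of a word of
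length $\ell$ in rank at most $j$ changes its value in rank at most
$\ell j$.

\begin{theorem}[Thompson \cite{Tho}]\label{thm:thompson}
For every field $k$ and every $u\ge3$, each element of $SL_u(k)$ is a
commutator of two elements of $GL_u(k)$.
\end{theorem}

The first part of the next lemma is due to Dieudonn\'e \cite{Die}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $C\in GL(V)$ and $\rk(C-1)\le2u$, then $C=C_1C_2$ with
$C_i\in GL(V)$ and $\rk(C_i-1)\le u$.
\item If two subspaces of equal dimension both meet a subspace $U_1$
trivially, then they have a common complement containing $U_1$.
\item If $\dim W+\dim U=n$ and $\dim(W\cap U)=j$, then there is
$s\in GL(V)$ with $\rk(s-1)\le j$ and $sW\cap U=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vector space is never the union of two proper subspaces. This gives
(2), by adding one vector at a time.

For (1), let $F=\ker(C-1)$ and $v\notin F$. Then $Cv\notin F$, so some
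functional $f$ vanishes on $F$ and has $f(v)\ne0$ and $f(Cv)=1$. The map
$s=1+(v-Cv)f$ has determinant $f(v)$, and $sC$ fixes $F$ and $v$. By
induction, $C$ is a product of at most $\rk(C-1)$ invertible maps that
differ from $1$ in rank one.

For (3), choose a complement $J$ of $W+U$. It has dimension $j$. Take
$s=1+\nu$, where $\nu:V\to J$ vanishes on $J$ and is injective on
$W\cap U$.
\end{proof}

\subsection{Pencils}

We show that an endomorphism, considered modulo a subspace, is close to a
direct sum of $m$ equal pieces.

\begin{lemma}\label{lem:pencil}
Let $Z\in\End(V)$, let $P\subset V$ be a subspace, let $1\le m\le n$, and
put $\eta=\sqrt{mn}$. There are a decomposition $V=T^m\oplus V_*$ with
$\dim V_*<m$, an endomorphism $Z_T$ of $T$, a subspace $P_T\subset T$ and
$Z'\in\End(V)$ such that
\begin{enumerate}
\item $\im(Z-Z')\subset P$ and $\rk(Z'-Z_T^{\oplus m}\oplus1)\le4\eta$;
\item $P_T^m$ is a subspace of $P$ of codimension at most $2\eta$.
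\end{enumerate}
If $P=0$ and $Z$ is invertible, then $Z_T$ is invertible.
\end{lemma}

\begin{proof}
Let $\pi:V\to V/P$ be the projection, and consider the pencil
$(\pi,\pi Z)$. Kronecker's classification holds over every field
\cite[Theorem 4.3.2]{Ben}. As $\pi$ is surjective, it says that the
pencil is the direct sum of a pencil on which $\pi$ is bijective and of
pencils whose source has a basis $v_1,\dots,v_j$ with
$$\pi v_1=0,\qquad\pi Zv_i=\pi v_{i+1}\ \ (i<j),\qquad\pi Zv_j=0.$$
Call the latter summands marked blocks. Their first vectors form a basis
of $P$. Define $Z'v_i=v_{i+1}$ and $Z'v_j=0$ on each marked block, and
$Z'=\pi^{-1}\circ(\pi Z)$ on the remaining summand. Then
$\im(Z-Z')\subset P$.

Decompose the remaining summand according to the invariant factors of
$Z'$, and call these cyclic pieces unmarked blocks. Each also has a basis
with $Z'v_i=v_{i+1}$ for $i<j$. Since invariant factors divide each
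other, two blocks of the same kind and dimension are isomorphic.

Collect blocks of the same kind and dimension into as many packets of $m$
blocks as possible. Suppose that $b$ blocks are left over. Fewer than
$2m$ of them have any given dimension, so the $i$-th smallest has
dimension at least $i/(2m)$. Hence $b^2/(4m)\le n$, that is,
$b\le2\eta$.

Concatenate the bases of the leftover blocks. Cut this sequence into $m$
consecutive strings of equal length and a remainder of length less than
$m$, and let $V_*$ be the span of the remainder. Define $Z''$ to be $Z'$
on the packets, the cyclic shift on each string, and the identity on
$V_*$. Then $Z''=Z_T^{\oplus m}\oplus1$, where $T$ is the sum of one
string and one block from each packet. The maps $Z'$ and $Z''$ agree on
all basis vectors except the last ones of leftover blocks, the last ones
of strings, and those in the remainder. Thus
$\rk(Z'-Z'')\le b+2m\le4\eta$.

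Let $P_T$ be spanned by the first vectors of the marked blocks in $T$.
Then $P_T^m$ has codimension at most $b$ in $P$. The last assertion holds
because $Z'=Z$ when $P=0$.
\end{proof}

\subsection{Subspaces of Small Growth}

\begin{definition}
A pair of integers $M\ge2$, $d\ge1$ is \textbf{admissible} for $n$ if
$Md\le n$ and, in case $k$ is finite,
$$2^d\ge5M\cdot2^{n/(Md)}.$$
For such a pair we write
$$m=Md,\qquad t=\lfloor n/m\rfloor,\qquad\eta=\sqrt{mn}.$$
\end{definition}

Note that $d\le\eta$ and $n/M-d<dt\le n/M$. We fix an admissible pair for
the rest of this section. Let $\tilde k=k$ if $k$ is finite, and let
$\tilde k$ be an algebraic closure of $k$ otherwise.

\begin{definition}
Let $\mathcal Q$ be a set of subspaces of $V\otimes\tilde k$. A subspace
$U\subset V$ is \textbf{balanced} for $\mathcal Q$ if $\dim U=dt$ and
$$\dim\big((U\otimes\tilde k)\cap Q\big)\le\frac{\dim Q}{M}
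\quad\text{for all }Q\in\mathcal Q.$$
\end{definition}

\begin{lemma}\label{lem:growth}
Let $Z\in\End(V)$ and $P\subset V$, and let $|\mathcal Q|\le5\cdot2^t$.
There is a subspace $U$, balanced for $\mathcal Q$, such that
$$\dim(P+U+ZU)\le\Big(1-\frac1M\Big)\dim P+\dim U+5\eta.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:pencil}, so that $\dim T=t$. Let $K=k$ if $k$ is
infinite and $K=\mathbb F_{q^d}$ otherwise. In both cases $K$ acts on
$k^d$, hence on $T^d=T\otimes k^d$. This action commutes with
$Z_T^{\oplus d}$ and preserves $P_T^d$. For $\lambda\in K$ put
$$U_\lambda=\{(s,\lambda s,\dots,\lambda^{M-1}s):s\in T^d\}
\subset(T^d)^M\subset V.$$
By the Vandermonde determinant, the sum of any $M$ distinct $U_\lambda$
is direct. So each $Q\in\mathcal Q$ violates the balancing inequality for
at most $M-1$ values of $\lambda$. By admissibility
$|K|>(M-1)|\mathcal Q|$, and some $U=U_\lambda$ is balanced.

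The space $U$ is stable under $Z_T^{\oplus m}\oplus1$, so
$$\dim(P+U+ZU)=\dim(P+U+Z'U)\le\dim(P+U)+4\eta.$$
Moreover $\dim(P\cap U)\ge d\dim P_T\ge(\dim P-2\eta)/M$, and the lemma
follows.
\end{proof}

\subsection{Invariant Complements}

A subspace need not have a complement that is invariant under a given
operator. The next lemma shows that balanced subspaces nearly do.

\begin{lemma}\label{lem:complement}
Let $Y\in GL(V)$. There are $Y'\in GL(V)$ with $\rk(Y-Y')\le4\eta$ and a
set $\mathcal Q$ of at most $2^t$ subspaces of $V\otimes\tilde k$ with
the following property. If $W_1,\dots,W_5$ are balanced for $\mathcal Q$,
then there is a $Y'$-invariant subspace $V'\subset V$ of codimension at
most $dt$ such that $\dim(W_i\cap V')\le2d$ for all $i$.
\end{lemma}

\begin{proof}
\begin{description}
\item[Step 1] Apply Lemma \ref{lem:pencil} to $Y$ with $P=0$, and let
$Y'=Y_T^{\oplus m}\oplus1$. Let $E\subset\End(T)$ be the centralizer of
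$Y_T$, and let $\Phi$ be the space of $d\times m$ matrices over $E$. We
view $\phi\in\Phi$ as a map $V\to T^d$ that vanishes on $V_*$. Its kernel
is $Y'$-invariant of codimension at most $dt$. We will take
$V'=\ker\phi$.

\item[Step 2] In this step we extend scalars to $\tilde k$ and omit this
from the notation. Write $T=\bigoplus T_i$ as a sum of indecomposable
$Y_T$-modules. An $E$-stable subspace $S\subset T$ is the sum of the
submodules $S\cap T_i$, and the submodules of $T_i$ form a chain. So
there are at most $\prod(\dim T_i+1)\le2^t$ such $S$. Let $\mathcal Q$
consist of the subspaces
$$Q_S=S^m\oplus V_*.$$

For $f=(f_1,\dots,f_d)\in(T^d)^*$, let $S(f)\subset T$ be the annihilator
of $\sum_if_iE\subset T^*$. It is $E$-stable. Fix $S$ and let
$c=t-\dim S$. The functionals $f$ with $S(f)=S$ lie in a vector space of
dimension $dc$. For each of them, the linear map $\Phi\to V^*$,
$\phi\mapsto f\phi$, has image $Q_S^\perp$. Hence, if $W$ is balanced,
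the condition $f\phi|_W=0$ defines a subspace of $\Phi$ of codimension
\begin{equation}\label{eq:codim}
\dim W-\dim(W\cap Q_S)\ge dt-\frac{m\dim S+m}{M}=dc-d.
\end{equation}
On the other hand $\dim W=\dim T^d$. So for fixed $\phi$, the functionals
$f$ with $f\phi|_W=0$ form a space of dimension $\dim(W\cap\ker\phi)$.

\item[Step 3] Let $I_W$ be the set of pairs $(f,\phi)$ over $\tilde k$
with $f\phi|_W=0$. If $k$ is infinite, \eqref{eq:codim} gives
$\dim I_W\le\dim\Phi+d$. Hence $\dim(W\cap\ker\phi)\le d$ on a dense open
subset of $\Phi\otimes\tilde k$. The intersection of these subsets for
$W_1,\dots,W_5$ has a $k$-point.

If $k$ is finite, \eqref{eq:codim} gives $|I_W|\le2^tq^d|\Phi|$. By
averaging, some $\phi$ satisfies
$$\sum_{i=1}^5q^{\dim(W_i\cap\ker\phi)}\le5\cdot2^tq^d\le q^{2d},$$
where the last inequality follows from admissibility.
\end{description}
\end{proof}

\section{Compression and Extension}\label{sec:operations}

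\subsection{Systems}

To include non-orientable surfaces, we treat two words $\omega(A,B)$ at
once. Each comes with an integer $\kappa$ and a condition $(*)$ on an
element $H\in GL(V)$:
\begin{center}
\begin{tabular}{ccl}
$\omega(A,B)$&$\kappa$&condition $(*)$\\\hline
$[A,B]$&$2$&$\det H=1$\\
$A^2$&$1$&$k$ is infinite and $\det H$ is a square in $k$
\end{tabular}
\end{center}

\begin{definition}
A \textbf{system} on $V$ is a tuple $(A,B,X,Y,H)\in GL(V)^5$. Its
\textbf{defect} is $\rk(R-1)$, where
\begin{equation}\label{eq:R}
R=\omega(A,B)\,YH^{-1}XY^{-1}X^{-1}.
\end{equation}
\end{definition}

If $D=YHY^{-1}$, then $R=\omega(A,B)D^{-1}[Y,X]$. Therefore
\begin{equation}\label{eq:defect}
\rk(R-1)=\rk\big([Y,X]\,\omega(A,B)-YHY^{-1}\big).
\end{equation}

Given a decomposition $V=V'\oplus U$ and $g\in GL(V)$, let
$g^\flat\in\End(V')$ be the restriction of $g$ to $V'$ followed by the
projection along $U$. It is invertible if and only if $gV'\cap U=0$. In
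that case, for all $v\in V'$,
\begin{equation}\label{eq:error}
g^\flat v-gv\in U,\qquad(g^\flat)^{-1}v-g^{-1}v\in g^{-1}U.
\end{equation}
In particular $\rk(g-g^\flat\oplus1)\le2\dim U$.

\subsection{Compression}

Put $Z=AB$ if $\kappa=2$, and $Z=A$ if $\kappa=1$.

\begin{lemma}\label{lem:cut}
Let $(A,B,X,Y,H)$ be a system on $V=V'\oplus U$, and put $P=\im(R-1)$.
Suppose that $YV'=V'$ and that $gV'\cap U=0$ for
$g\in\{A,B^{-1},X,H\}$. Then the system
$$A_0=A^\flat,\quad B_0=((B^{-1})^\flat)^{-1},\quad X_0=X^\flat,\quad
Y_0=Y|_{V'},\quad H_0=H^\flat$$
on $V'$ has defect at most
$$\dim(P+U+ZU)+(\kappa-1)\dim U.$$
\end{lemma}

\begin{proof}
Write \eqref{eq:R} as a product of letters $s_1\cdots s_\ell$, and let
$R_0=s^0_1\cdots s^0_\ell$ be the same word in the new system. For
$v\in V'$,
$$R_0v-Rv=\sum_{j=1}^\ell s_1\cdots s_{j-1}\,(s^0_j-s_j)\,
s^0_{j+1}\cdots s^0_\ell v.$$
We locate each term by \eqref{eq:error}.
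\begin{itemize}
\item If $\kappa=2$, the letters $A,B,A^{-1},B^{-1}$ contribute to $U$,
$ABU$, $ABA^{-1}U$ and $ABA^{-1}U$ respectively.
\item If $\kappa=1$, the two letters $A$ contribute to $U$ and $AU$.
\item The letters $Y^{\pm1}$ contribute $0$.
\item The letters $H^{-1}$ and $X$ both contribute to
$\omega(A,B)YH^{-1}U$.
\item The letter $X^{-1}$ contributes to $RU\subset P+U$.
\end{itemize}
Since $Rv-v\in P$, we get $\im(R_0-1)\subset V'\cap W$, where $W$ is the
sum of $P+U+ZU$ and $\kappa$ further translates of $U$. As $W$ contains
$U$, we have $\dim(V'\cap W)=\dim W-\dim U$.
\end{proof}

\begin{proposition}\label{prop:compress}
There is an absolute constant $c_1\ge1$ with the following property. Let
$(A,B,X,Y,H)$ be a system on $V$ of defect $\rho$, and let $(M,d)$ be
admissible for $n$. Then there are a decomposition $V=V'\oplus U$ and a
system $(A_0,B_0,X_0,Y_0,H^\flat)$ on $V'$ such that, with $u=\dim U$,
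\begin{enumerate}
\item $n/M-c_1\eta\le u\le n/M$;
\item the new defect is at most $(1-1/M)\rho+\kappa u+c_1\eta$;
\item $\rk(g-g_0\oplus1)\le2u+c_1\eta$ for $g=A,B,X,Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{description}
\item[Step 1] Take $Y'$ and $\mathcal Q$ from Lemma \ref{lem:complement},
and replace $Y$ by $Y'$. Then $P=\im(R-1)$ has dimension at most
$\rho+8\eta$. Let $G=\{1,A,B^{-1},X,H\}$. Lemma \ref{lem:growth} gives a
subspace $U_0$, balanced for $\{gQ:g\in G,\ Q\in\mathcal Q\}$, with
\begin{equation}\label{eq:growth}
\dim(P+U_0+ZU_0)\le(1-1/M)\rho+dt+O(\eta).
\end{equation}

\item[Step 2] The subspaces $g^{-1}U_0$ for $g\in G$ are balanced for
$\mathcal Q$. By Lemma \ref{lem:complement}, there is a $Y$-invariant
subspace $V'$ of codimension $u\le dt$ such that
$$\dim(gV'\cap U_0)\le2d\quad\text{for all }g\in G.$$
The case $g=1$ shows that $u\ge dt-2d$. This gives (1).

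\item[Step 3] Let $U_1$ be a complement in $U_0$ of
$(V'\cap U_0)+(HV'\cap U_0)$. By Lemma \ref{lem:basic}(2), $V'$ and $HV'$
have a common complement $U\supset U_1$. The space $U_1$ has codimension
at most $4d$ in both $U_0$ and $U$. Hence $\dim(gV'\cap U)\le6d$ for
$g\in G$. By Lemma \ref{lem:basic}(3), we may change $A$, $B^{-1}$ and
$X$ in rank at most $6d$ so that the hypotheses of Lemma \ref{lem:cut}
hold. We leave $Y$ and $H$ as they are.

\item[Step 4] Step 3 changes $R$ and $Z$ in rank $O(d)$, and $d\le\eta$.
So for the modified system, \eqref{eq:growth} gives
$$\dim(P+U+ZU)\le(1-1/M)\rho+u+O(\eta).$$
Now (2) follows from Lemma \ref{lem:cut}. Finally, each matrix was
changed in rank $O(\eta)$ before being compressed, which gives (3).
\end{description}
\end{proof}

\subsection{Extension}

Given $V=V'\oplus U$, we write elements of $GL(V)$ as block matrices and
put
$$N_+=\left\{\begin{pmatrix}1&*\\0&1\end{pmatrix}\right\},\qquad
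N_-=\left\{\begin{pmatrix}1&0\\ *&1\end{pmatrix}\right\}.$$
Both groups are normalized by the block diagonal matrices. We will use
two standard facts.
\begin{enumerate}
\item[(a)] If $g^\flat$ is invertible, then
$g\in N_-(g^\flat\oplus z)N_+$ for some $z\in GL(U)$.
\item[(b)] Suppose that $S\in GL(V')$ and $w\in GL(U)$ have coprime
characteristic polynomials. Then every element of $N_+(S\oplus w)N_+$ is
conjugate to $S\oplus w$ under $N_+$, and likewise for $N_-$. Indeed, the
Sylvester maps $\xi\mapsto\xi w-S\xi$ and $\xi\mapsto\xi S-w\xi$ are
bijective.
\end{enumerate}

\begin{proposition}\label{prop:extend}
Let $V=V'\oplus U$ with $u=\dim U\ge3$ and $2^u>n$. Let $H\in GL(V)$
satisfy $(*)$, and let $(A_0,B_0,X_0,Y_0,H^\flat)$ be a system on $V'$ of
defect at most $\kappa u$. Then there is a system $(A,B,X,Y,H)$ on $V$ of
defect $0$ such that
$$\rk(g-g_0\oplus1)\le3u\quad\text{for }g=A,B,X,Y.$$
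\end{proposition}

\begin{proof}
Let $C=R_0^{-1}$, where $R_0$ is the word \eqref{eq:R} of the given
system. Then $\rk(C-1)\le\kappa u$ and
\begin{equation}\label{eq:C}
C\,\omega(A_0,B_0)\,Y_0\,(H^\flat)^{-1}=X_0Y_0X_0^{-1}.
\end{equation}
\begin{description}
\item[Step 1] We find a product $\nu=\nu_1\cdots\nu_{2\kappa}$ with
$\nu^\flat=C$, where
$$\nu_{2i-1}=\begin{pmatrix}1&e_i\\0&1\end{pmatrix},\qquad
\nu_{2i}=\begin{pmatrix}1&0\\f_i&1\end{pmatrix}.$$
If $\kappa=1$, then $\nu^\flat=1+e_1f_1$, and we factor $C-1$ through
$U$. If $\kappa=2$, write $C=C_1C_2$ as in Lemma \ref{lem:basic}(1), and
choose $e_1,f_1$ with $C_1=1+e_1f_1$. Then
$$\nu^\flat=C_1\big(1+(e_2+C_1^{-1}e_1)f_2\big),$$
and we choose $e_2,f_2$ so that the second factor is $C_2$. By (a),
$$\nu\in N_-(C\oplus z)N_+,\qquad H\in N_-(H^\flat\oplus h)N_+$$
for some $z,h\in GL(U)$.

\item[Step 2] Let $a,b\in GL(U)$ be arbitrary, and put
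$\hat A=A_0\oplus a$ and $\hat B=B_0\oplus b$. Write ${}^gx=gxg^{-1}$.
For $l,l'\in N_-$ and $p,p'\in N_+$, the matrices
$$A=l\hat Ap,\qquad B=p'\hat Bl'$$
satisfy
\begin{align*}
[A,B]&=l\cdot{}^{\hat A}(pp')\cdot{}^{\hat A\hat B}l'\cdot
{}^{\hat A\hat B}(p^{-1})\cdot
{}^{\hat A\hat B\hat A^{-1}}(l^{-1}l'^{-1})\cdot
[\hat A,\hat B]\cdot p'^{-1},\\
A^2&=l\cdot{}^{\hat A}p\cdot{}^{\hat A}l\cdot\hat A^2\cdot p.
\end{align*}
In either case we can make the $2\kappa$ conjugated factors equal to
$\nu_1,\dots,\nu_{2\kappa}$. For the commutator, solve for $l',p,p',l$ in
this order. With these choices,
\begin{equation}\label{eq:omega}
\omega(A,B)\in N_-\big(C\omega(A_0,B_0)\oplus s\big)N_+,
\qquad s=z\,\omega(a,b).
\end{equation}

\item[Step 3] We choose $a,b,x,w\in GL(U)$ such that $w$ and $Y_0$ have
coprime characteristic polynomials and
\begin{equation}\label{eq:small}
swh^{-1}=xwx^{-1}.
\end{equation}
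From $\det\nu=1$ and \eqref{eq:C} we get
$$\det(z^{-1}h)=\det H/\det\omega(A_0,B_0).$$

Suppose that $\kappa=2$. This determinant is $1$, so by Theorem
\ref{thm:thompson} we can choose $a,b$ with $s=h$. Then \eqref{eq:small}
holds for $x=h$ and any $w$. If $k$ is infinite, take $w$ to be a nonzero
scalar that is not an eigenvalue of $Y_0$. If $k$ is finite, then
$q^u-1>\dim V'$, so some $\lambda\in\mathbb F_{q^u}^\times$ is not an
eigenvalue of $Y_0$. Take $w$ to be multiplication by $\lambda$ on
$U\cong\mathbb F_{q^u}$.

Suppose that $\kappa=1$. By $(*)$ the determinant above is a square, so
we can choose $a$ with $\det s=\det h$. By Theorem \ref{thm:thompson},
$h^{-1}s=[x_1,w]$ for some $x_1,w$, and \eqref{eq:small} holds for
$x=hx_1$. Since $k$ is infinite, multiplying $w$ by a suitable scalar
gives the coprimality.

\item[Step 4] By \eqref{eq:omega} and Step 1, write
$$\omega(A,B)=l_1\big(C\omega(A_0,B_0)\oplus s\big)p_1,\qquad
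H=l_2(H^\flat\oplus h)p_2$$
with $l_i\in N_-$ and $p_i\in N_+$. Put $Y=p_1^{-1}(Y_0\oplus w)p_2$. By
\eqref{eq:C} and \eqref{eq:small},
$$\omega(A,B)YH^{-1}=l_1\big(X_0Y_0X_0^{-1}\oplus xwx^{-1}\big)l_2^{-1}.$$
By (b), there are $p_3\in N_+$ and $l_3\in N_-$ with
$$Y={}^{p_3}(Y_0\oplus w),\qquad
\omega(A,B)YH^{-1}={}^{l_3(X_0\oplus x)}(Y_0\oplus w).$$
Put $X=l_3(X_0\oplus x)p_3^{-1}$. Then $\omega(A,B)YH^{-1}=XYX^{-1}$, so
the defect is $0$. Each $g=A,B,X,Y$ is the product of $g_0\oplus1$ and
three matrices that differ from $1$ in rank at most $u$. This gives the
estimate.
\end{description}
\end{proof}

\section{Stability of Surface Groups}\label{sec:stability}

\subsection{Uniform Openness}

\begin{theorem}\label{thm:open}
Let $n\ge3$ and $A,B,X,Y,D\in GL(V)$, and suppose that $D$ satisfies
$(*)$. If $\rk([Y,X]\,\omega(A,B)-D)=r$, then one obtains a solution of
$$[Y,X]\,\omega(A,B)=D$$
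in $GL(V)$ by changing $A,B,X,Y$ in rank $O(\beta(r,n))$.
\end{theorem}

\begin{proof}
We may assume that $r\ge1$.
\begin{description}
\item[Step 1] Let $c>0$ be a sufficiently small absolute constant, and
put
$$M=\Big\lfloor\min\big(\sqrt{n/(2r)},\,cn^\theta\big)\Big\rfloor.$$
If $M<2$, then $n=O(\beta(r,n))$ and any solution will do. One exists:
choose $A,B$ with $\det\omega(A,B)=\det D$, and apply Theorem
\ref{thm:thompson}.

So assume that $M\ge2$. Then $n/M=O(\beta(r,n))$, and
$n\ge(2/c)^{1/\theta}$ is large. If $k$ is infinite, put $d=1$. Then
$$\eta M^2/n=(M^5/n)^{1/2}\le c^{5/2}.$$
If $k$ is finite, put $d=\lceil2\sqrt{n/M}\,\rceil$. Then
$Md\le3\sqrt{Mn}$ and
$$\eta M^2/n\le\sqrt3\,(M^9/n)^{1/4}\le\sqrt3\,c^{9/4}.$$
For small $c$ we obtain, in both cases,
\begin{equation}\label{eq:budget}
r+3c_1\eta\le n/M^2.
\end{equation}
In particular $Md=\eta^2/n\le n/2$. For finite $k$ we also have
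$n/(Md)\le d/4$, and $2^{3d/4}\ge5M$ because $n$ is large. Thus $(M,d)$
is admissible for every integer between $n/2$ and $n$.

\item[Step 2] Put $H=Y^{-1}DY$. By \eqref{eq:defect}, the system
$(A,B,X,Y,H)$ has defect $r$. Apply Proposition \ref{prop:compress}
twice, with the same pair $(M,d)$. We get decompositions
$$V=V_1\oplus U_1,\qquad V_1=V_2\oplus U_2,$$
and systems on $V_1$ and $V_2$ of defects $\rho_1$ and $\rho_2$. Let
$u_i=\dim U_i$ and $u=u_1+u_2$. Then $\rho_1\le r+\kappa u_1+c_1\eta$, so
\begin{align*}
\rho_2&\le(1-1/M)(r+\kappa u_1+c_1\eta)+\kappa u_2+c_1\eta\\
&\le\kappa u+r+2c_1\eta-u_1/M\\
&\le\kappa u+r+3c_1\eta-n/M^2\\
&\le\kappa u
\end{align*}
by \eqref{eq:budget}. Moreover $n/(2M)\le u\le2n/M$. As $n$ is large and
$M\le n^{1/5}$, we have $u\ge3$ and $2^u>n$.

\item[Step 3] The last matrix of the system on $V_2$ is $H^\flat$ for the
decomposition $V=V_2\oplus(U_1\oplus U_2)$. So Proposition
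\ref{prop:extend} gives a system $(A',B',X',Y',H)$ on $V$ of defect $0$.
Its matrices differ from $A,B,X,Y$ in rank $O(u+\eta)=O(n/M)$. By
\eqref{eq:defect},
$$[Y',X']\,\omega(A',B')=Y'HY'^{-1}.$$
Conjugate $A',B',X',Y'$ by $YY'^{-1}$, which differs from $1$ in rank
$O(n/M)$. The right hand side becomes $YHY^{-1}=D$.
\end{description}
\end{proof}

\subsection{Surface Groups and Fuchsian Groups}

\begin{theorem}\label{thm:groups}
The following groups are rank stable over $k$:
\begin{enumerate}
\item $\Gamma_g$ for $g\ge2$;
\item the groups
$$\langle y,x,a,b,z_1,\dots,z_p\mid z_1^{m_1},\dots,z_p^{m_p},\
[y,x][a,b]\,v\rangle,$$
where $m_i\ge0$ and $v$ is any word in $z_1,\dots,z_p$;
\item if $k$ is infinite, the fundamental group of every closed
non-orientable surface of genus at least $3$.
\end{enumerate}
In each case, if all relators differ from $1$ in rank at most $r$, then
the generators need only be changed in rank $c_2\beta(r,n)$. The constant
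$c_2$ is absolute in case (1), and depends only on the presentation in
the other cases.
\end{theorem}

The groups in (2) include the cocompact Fuchsian groups of genus at least
$2$, and the fundamental groups of closed non-orientable surfaces of
genus at least $5$.

\begin{proof}
If $r=0$, nothing has to be changed. If $r\ge1$ and $n\le2$, take the
trivial representation. So let $1\le r\le n$ and $n\ge3$. Since
$\beta(r,n)/n\le2(r/n)^\theta$, it suffices to prove the estimate.

For (1), apply Theorem \ref{thm:open} to $(Y,X,A,B)=(A_1,B_1,A_2,B_2)$
and
$$D=\big([A_3,B_3]\cdots[A_g,B_g]\big)^{-1}.$$

For (2), let $Z_i$ be the matrix assigned to $z_i$. We first arrange that
$Z_i^{m_i}=1$ and $\det Z_i=1$. If $m_i=0$, a change of rank one is
enough. Otherwise $\ker(Z_i^{m_i}-1)$ has codimension at most $r$.
Decompose it into cyclic $Z_i$-modules. Each has dimension at most $m_i$,
and its determinant is an $m_i$-th root of unity. Choose a maximal
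collection of summands whose determinants have product $1$. Fewer than
$m_i$ summands are left, because any $m_i$ elements of an abelian group
of order at most $m_i$ have a nonempty subproduct equal to $1$. Keep
$Z_i$ on the chosen summands, and replace it by the identity on a
complement. This is a change of rank at most $r+m_i^2$.

Now $D=v(Z_1,\dots,Z_p)^{-1}$ has determinant $1$, and
$\rk([Y,X][A,B]-D)$ is at most $r$ times a constant that depends on the
presentation. Theorem \ref{thm:open} finishes the proof of (2).

For (3), the group of genus $p+3$ has the presentation
$$\langle y,x,a,z_1,\dots,z_p\mid[y,x]a^2z_1^2\cdots z_p^2\rangle.$$
Apply Theorem \ref{thm:open} with $\omega=A^2$ and
$D=(Z_1^2\cdots Z_p^2)^{-1}$.
\end{proof}

\section{A Lower Bound}\label{sec:lower}

In this section $k$ is algebraically closed, $V=k^n$ and $2\le r\le n$.
For $\mathbf g=(Y,X,A,B)\in GL_n^4$, write
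$$\mu(\mathbf g)=[Y,X][A,B]=s_1\cdots s_8$$
as a product of letters. Given a second tuple $\mathbf g'$ with letters
$s_j'$, let $\delta_1,\dots,\delta_4$ be the ranks of the differences of
corresponding entries of $\mathbf g$ and $\mathbf g'$. Put
$$\Delta=\sum_{i=1}^4\delta_i,\qquad
W(\mathbf g,\mathbf g')=\sum_{j=1}^8s_1\cdots s_{j-1}\im(s_j'-s_j).$$
Thus $\dim W(\mathbf g,\mathbf g')\le2\Delta$.

\subsection{Expansion of General Tuples}

\begin{lemma}\label{lem:general}
There is a dense open subset $\Omega\subset GL_n^4\times Gr(r,n)$ with
the following property. If $(\mathbf g,P)\in\Omega$,
$P\subset W(\mathbf g,\mathbf g')$ and $\Delta\le n/4$, then
$$\dim W(\mathbf g,\mathbf g')\ge r+\Delta-4\Delta^2/n.$$
\end{lemma}

\begin{proof}
Let $\gamma=[Y,X]$, and put
$$\sigma_1={}^{YX}X,\quad\sigma_2={}^{YX}(Y^{-1}),\quad
\sigma_3={}^{\gamma AB}B,\quad\sigma_4={}^{\gamma AB}(A^{-1}).$$
These four words generate the free group on $Y,X,A,B$, so they form a
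basis of it. Hence $\mathbf g\mapsto(\sigma_1,\dots,\sigma_4)$ is an
automorphism of the variety $GL_n^4$.

We have $\im(g'^{-1}-g^{-1})=g^{-1}\im(g'-g)$. So the two occurrences of
the $i$-th generator contribute to $W=W(\mathbf g,\mathbf g')$ a subspace
of dimension $\delta_i$ and its image under $\sigma_i$.

Fix the integers $\delta_i$ and $\alpha$, and a subspace $W$ of dimension
$\alpha$. The condition $P\subset W$ has codimension $r(n-\alpha)$. The
condition that $\sigma_i$ maps some $\delta_i$-dimensional subspace of
$W$ into $W$ has codimension at least
$\delta_i(n-\alpha)-\delta_i\alpha$. Letting $W$ vary, the pairs
$(\mathbf g,P)$ that admit such a $W$ have codimension at least
$$r(n-\alpha)+\Delta(n-2\alpha)-\alpha(n-\alpha)
=(r+\Delta-\alpha)(n-\alpha)-\Delta\alpha.$$
Remove the closures of these finitely many loci whenever this number is
positive, and let $\Omega$ be what is left. On $\Omega$ we have
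$(r+\Delta-\alpha)(n-\alpha)\le\Delta\alpha$. The lemma follows because
$\alpha\le2\Delta\le n/2$.
\end{proof}

\subsection{Optimality of the Square Root}

\begin{theorem}\label{thm:lower}
There are $\mathbf g\in GL_n^4$ and $D\in SL_n$ with
$\rk(\mu(\mathbf g)-D)=r$ such that every $\mathbf g'$ with
$\mu(\mathbf g')=D$ has $\Delta\ge\sqrt{rn}/4$.
\end{theorem}

\begin{proof}
Let $\mathbf g^*$ be the tuple of inverse transposes of $(B,A,X,Y)$. The
letters of $\mu(\mathbf g^*)$ are $s_8^\top,\dots,s_1^\top$, so
$\mu(\mathbf g^*)=\mu(\mathbf g)^\top$. Choose a general triple
$(\mathbf g,P,P^*)$, and let $K=(P^*)^\perp$. Then
$$(\mathbf g,P)\in\Omega,\qquad(\mathbf g^*,P^*)\in\Omega,\qquad
V=K\oplus\mu(\mathbf g)^{-1}P.$$
Let $C$ act as the identity on $K$, and on $\mu(\mathbf g)^{-1}P$ with
determinant $1$ and no eigenvalue $1$. This is possible because $r\ge2$.
Put $D=\mu(\mathbf g)C$. Then $D-\mu(\mathbf g)$ has image $P$, and its
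transpose has image $P^*$.

Suppose that $\mu(\mathbf g')=D$. We may assume that $\Delta\le n/4$. Put
$W=W(\mathbf g,\mathbf g')$ and $W^*=W(\mathbf g^*,(\mathbf g')^*)$. The
identity
$$D-\mu(\mathbf g)=\sum_{j=1}^8s_1\cdots s_{j-1}\,(s_j'-s_j)\,
s_{j+1}'\cdots s_8'$$
expresses the left hand side as a composition
$$V\longrightarrow\bigoplus_{j=1}^8\im(s_j'-s_j)\longrightarrow V$$
through a space of dimension $2\Delta$. The second map has image $W$. By
descending induction on $j$, the kernel of the first map is
$$\bigcap_{j=1}^8\ker\big((s_j'-s_j)s_{j+1}\cdots s_8\big)=(W^*)^\perp.$$
Hence $P\subset W$ and $P^*\subset W^*$. Sylvester's rank inequality and
Lemma \ref{lem:general} now give
$$r\ge\dim W+\dim W^*-2\Delta\ge2r-8\Delta^2/n.$$
Thus $\Delta^2\ge rn/8$.
\end{proof}

\end{document}
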